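# Ricci-flat manifolds of slow volume growth: the 4/3 gap and uniqueness of asymptotic cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complete Ricci-flat four-manifold with volume growth of order less than 4/3 converges exponentially to a flat cylinder. No hypothesis on curvature, topology or collapsing is needed, and the exponent is sharp. In every dimension, we prove the conjecture of Yan and Zhu: if a Ricci-flat manifold of linear volume growth has one smooth asymptotic cylinder, then it has no other asymptotic limit.

## 1. Introduction

Let $(M^n,g)$ be a complete, connected, noncompact Ricci-flat manifold. Fix $o\in M$ and put $v(r)=\operatorname{vol}B_r(o)$. By Calabi and Yau, $v(r)\ge cr$ for $r\ge1$. We say that $M$ has *linear volume growth* if $v(r)=O(r)$, and is *noncollapsed* if $\inf_x\operatorname{vol}B_1(x)>0$. An *asymptotic limit* is a pointed Gromov–Hausdorff limit of $(M,g,x_i)$ with $x_i\to\infty$.

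**Previous results.** Suppose $M$ is noncollapsed with linear volume growth. Zhu [Z], building on work of Sormani, showed that every asymptotic limit is a cylinder. Yan and Zhu [YZ1] proved uniqueness and exponential convergence, assuming a local $L^{n/2}$ curvature bound and an integrable cross section. For $n=4$ these two assumptions are automatic, but noncollapsing is still assumed. By analogy with the theorem of Colding and Minicozzi for cones [CM], they conjectured that one smooth limit implies uniqueness. In [YZ2] they obtain this, with a rate, assuming that some harmonic function is asymptotic to a Busemann function.

In dimension four, Euclidean volume growth alone determines the structure of the end, by Cheeger–Naber [CN] and Bando–Kasue–Nakajima [BKN]. The known classifications of collapsed ends assume more. Chen–Chen [ChC] and Sun–Zhang [SZ] treat hyperkähler metrics with curvature decay or finite energy. Li–Zhang [LZ] classify asymptotic cones under quadratic curvature decay. Ozuch [O] derives finite energy from $b_2<\infty$. These hypotheses can fail, since there are Ricci-flat four-manifolds of infinite topological type [AKL].

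**New results.**

**Theorem A.** *Let $(M^4,g)$ be complete, noncompact and Ricci-flat, with $v(r)=O(r^\alpha)$ for some $\alpha<4/3$. Then each end is ALH. That is, it is diffeomorphic to $[0,\infty)\times N$ for a closed flat three-manifold $(N,\gamma_\infty)$, and for some $c>0$,*
$$|\nabla^j(g-dr^2-\gamma_\infty)|=O(e^{-cr})\qquad(j\ge0).$$

In particular, noncollapsing, linear growth, finite energy and finite topological type are all conclusions. The Tian–Yau metrics [TY] have $v(r)\asymp r^{4/3}$ and are not ALH, so the exponent is sharp.

**Theorem B.** *Let $(M^n,g)$ be complete, noncompact and Ricci-flat, with linear volume growth. Suppose one asymptotic limit is $\mathbb R\times N$, where $(N,g_0)$ is a smooth closed Riemannian $(n-1)$-manifold. Then every asymptotic limit is isometric to $\mathbb R\times N$, and the convergence is smooth.*

This is the Yan–Zhu conjecture, without its noncollapsing hypothesis. We do not treat the borderline $v(r)=o(r^{4/3})$ in Theorem A, and we claim no rate in Theorem B.

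**Method.** Both proofs use a $p$-harmonic exhaustion with $p>n$ and a monotonicity formula of the kind familiar from nonlinear potential theory (compare [AFM]).

For Theorem A, we show that the injectivity radius is typically at least about $v(r)^{-1/4}$. Creating curvature at injectivity radius $\iota$ costs energy of order $\iota^2$, while the energy available is $v(r)/r^2$. These balance exactly at $v(r)=r^{4/3}$. We transport short loops as in [Mi, ChC], and we use the Gauss equation as in [YZ1].

For Theorem B, we use approximate conservation laws in place of a Łojasiewicz inequality. They come from Lipschitz vector fields that are logarithmic for a reduced Einstein–Hilbert action. Logarithmic vector fields have been used for instability problems in mechanics [BP].

If $M$ has two ends, it splits. If it is flat with $v(r)=o(r^2)$, it is a flat line bundle over a closed flat manifold. Both theorems are clear in these cases, so **we assume that $M$ is nonflat and has one end.** We use throughout that Gromov–Hausdorff convergence of Ricci-flat $n$-manifolds to a smooth $n$-manifold is smooth [A, CC]. Constants $C,c>0$ may depend on $M$.

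## 2. A $p$-harmonic exhaustion

Here $v(r)=O(r^\alpha)$ with $1\le\alpha<2$, and $p=n+2$. Let $r=d(o,\cdot)$ and let $K$ be a small closed ball about $o$. Recall that $p$-harmonic functions satisfy local $C^{1,\beta}$ estimates [T] and are smooth off their critical set. A positive one on $B_R(x)$ satisfies $|\nabla\log u|\le C/R$ on $B_{R/2}(x)$ [WZ].

Every closed connected two-sided hypersurface separates $M$. Otherwise the associated infinite cyclic cover would have more than two ends, contrary to the splitting theorem.

**Lemma 2.1.** *There is a proper continuous $u:M\to[0,\infty)$, vanishing exactly on $K$ and $p$-harmonic elsewhere, with the following properties. Put $w=|\nabla u|$ and $\Sigma_t=\{u=t\}$.*

1. *The field $w^{p-2}\nabla u$ has flux $1$ around $K$.*
2. *For large $r$, we have $u\le Cr$ and $w\le Cu/r\le C$.*
3. *If a component of $\Sigma_t$, $t>0$, is a closed hypersurface on which $w>0$, then it is all of $\Sigma_t$.*

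*Proof.* On a smooth exhaustion, take $p$-harmonic functions $u_j$ that vanish on $K$, are constant on the outer boundary, and have flux $1$. Then $\int_{\{u_j<t\}}|\nabla u_j|^p\le t$. Apply Morrey's inequality to $\min(u_j,t)$ with $t=\max_{B_R}u_j$. It gives $t^p\le CR^pt/v(R)$, so $t\le CR$. A subsequence therefore converges to a function $u$ satisfying (1) and (2).

The flux gives $1\le C(\max_{B_{2R}}u)^{p-1}v(2R)R^{-p}$, so $u$ is unbounded. Choose a compact connected smooth domain $D\supset B_R$ with connected complement and $\partial D\subset B_{2R}$. By the separation property, $\partial D$ is connected. A Harnack chain of bounded length and the maximum principle give $u_j\ge c\max_{B_R}u_j$ outside $D$. Thus $u$ is proper.

The hypersurface in (3) has positive flux, so it encloses $K$. By the strong maximum principle, $u<t$ inside it and $u>t$ outside. ∎

Put $\langle F\rangle_t=\int_{\Sigma_t}Fw^{p-1}$. For almost every $t$ this is a probability average. The coarea formula and the equation give
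$$\int Fw^p=\int\langle F\rangle_t\,dt,\qquad \frac d{dt}\langle F\rangle_t=\langle w^{-1}\partial_\nu F\rangle_t,\tag{2.1}$$
where $\nu=\nabla u/w$. The second identity holds distributionally for locally Lipschitz $F$.

On $\{w>0\}$ let $k=\nabla^2u/w$, $A=k|_{\nu^\perp}$ and $H=\operatorname{tr}A$. The equation says that $H=-(p-1)\partial_\nu\log w$. Since $p>n$,
$$q:=|A|^2-\frac{H^2}{p-1}+(p-2)|\nabla^\Sigma\log w|^2\asymp|k|^2 .$$
Define $Y(t)=-\langle\log w\rangle_t$ and $e(t)=\langle q/w^2\rangle_t$.

**Lemma 2.2.** *The function $Y$ agrees almost everywhere with a concave nondecreasing function. We have $I:=(p-1)Y'=\langle H/w\rangle$ and $e\le-I'$, with equality on intervals of regular values. For $t\ge2$,*
$$Y(t)\le\frac{\alpha-1}{p-\alpha}\log t+C,\qquad \int_t^\infty e\le I(t)\le\frac{C\log t}t,\qquad \int_1^t s\,e(s)\,ds\le(p-1)Y(t)+C.\tag{2.2}$$

*Proof.* Let $\phi=\log w$ and $\mathcal LF=\operatorname{div}\big(w^{p-2}(\nabla F+(p-2)F_\nu\nu)\big)$. Bochner's formula and $\Delta u=-(p-2)w\phi_\nu$ give
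$$\operatorname{div}(w^{p-2}\nabla\phi)=w^{p-2}\big(|k|^2+(p-4)|\nabla\phi|^2-(p-2)(\phi_\nu^2+\partial_\nu\phi_\nu)\big).$$
Also $\operatorname{div}(w^{p-2}\phi_\nu\nu)=w^{p-2}(\partial_\nu\phi_\nu-\phi_\nu^2)$. Hence $\mathcal L\phi=w^{p-2}q$.

Let $\chi$ be smooth, convex, nondecreasing and constant near $-\infty$. Then $\chi(\phi)$ is smooth across the critical set, and $\mathcal L\chi(\phi)\ge\chi'(\phi)w^{p-2}q$. Multiply by $\psi(u)$, where $0\le\psi\in C_c^\infty(0,\infty)$, integrate by parts twice, and let $\chi$ tend to the identity. This gives $\int\psi e\le-(p-1)\int\psi''Y$. Thus $Y$ is concave. It is bounded below for $t\geq 1$, hence nondecreasing. The same truncation in (2.1) gives the formula for $I$.

Now use Jensen's inequality, then Hölder's inequality inside $B_R$ and $w\le Cu/r$ outside:
$$te^{(p-2)Y(t)}\le\int_{\{t<u<2t\}}w^2\le t^{2/p}v(R)^{1-2/p}+Ct^2R^{\alpha-2}.$$
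The choice $R=t^{(p-1)/(p-\alpha)}$ gives the bound on $Y$. The other two bounds follow from concavity and integration by parts. ∎

Put $G=w^{(p-2)/2}|k|$, extended by zero to $\{w=0\}$. Then $\int_{\{a<u<b\}}G^2\asymp\int_a^be$. Truncation in $w$ shows that $\xi=w^{(p-2)/2}\nu$ lies in $W^{1,2}_{\rm loc}$, with $|\nabla\xi|\le CG$. Define
$$\rho(x)=\inf_y\big(d(x,y)+|\mathrm{Rm}|(y)^{-1/2}\big),\qquad \eta(x,s)=\frac{s}{|\xi(x)|}\operatorname*{avg}_{B_s(x)}G .$$
The curvature scale $\rho$ is positive and $1$-Lipschitz. Whenever $\eta(x,s)$ appears, it is understood that $w(x)>0$ and $B_s(x)\cap K=\emptyset$.

**Lemma 2.3.** *If $s\le\rho(x)/10$ and $\eta=\eta(x,s)$ is sufficiently small, then on $B_{s/2}(x)$,*
$$|w/w(x)-1|+s^{j+1}|\nabla^jk|\le C_j\eta .$$
*If $n=4$, then also $s^{j+2}|\nabla^j\mathrm{Rm}|\le C_j\eta$.*

*Proof.* Normalize $s=w(x)=1$ and pull back by $\exp_x$ to a ball of bounded geometry. The usual count of preimages [CGT] bounds the average of the lifted $G$ by $C\eta$.

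Let $\bar\xi$ be the mean of $|\xi|$. The $C^{1,\beta}$ estimate shows that $\bar\xi\ge c$ and that $|\xi|/\bar\xi$ is uniformly Hölder on a slightly smaller ball. By Poincaré's inequality this function is $L^1$-close to $1$, so it is uniformly close to $1$. The equation is therefore uniformly elliptic, and all derivatives of $u$ are bounded.

Put $h=\nabla^2u$, $T=\mathrm{Rm}(\nabla u,\cdot,\cdot,\cdot)$ and $a=g+(p-2)\nu\otimes\nu$. Differentiate $a^{ij}h_{ij}=0$ twice, and use $\Delta\mathrm{Rm}=\mathrm{Rm}*\mathrm{Rm}$. We find that $a^{ij}\nabla_i\nabla_jh$ and $\Delta T$ are linear in $h,T,\nabla h,\nabla T$, with uniformly smooth coefficients. Since $T$ is an antisymmetrization of $\nabla h$, the pair $(h,T)$ is $O(\eta)$ in a negative Sobolev norm. Interior estimates for this linear system give the first claim.

In dimension four, a Weyl tensor satisfies $|W(\nu,\cdot,\cdot,\cdot)|^2=\frac14|W|^2$. So $T$ determines $\mathrm{Rm}$, which gives the second claim. ∎

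## 3. Local geometry in dimension four

In Sections 3–6 we take $n=4$, $p=6$ and $\alpha<4/3$. Thus $|\xi|=w^2$. Put
$$\iota=\min(\operatorname{inj},\rho/10).$$
Where $\operatorname{inj}<\rho/5$, there is a geodesic loop of length $2\operatorname{inj}$ without conjugate points. It varies smoothly with its base point and gives an upper barrier for $\operatorname{inj}$ of slope at most $1$. Hence $\iota$ is $1$-Lipschitz.

For large $r$ we have $c\iota^4\le v(2r)$, so
$$\iota\le Cr^{1/3},\qquad \iota w\le Cu^{1/3}.\tag{3.1}$$

**Lemma 3.1.** *For each $L\ge1$ there is $\eta_L>0$ such that $\eta(x,2L\iota(x))\le\eta_L$ implies $\rho(x)\ge L\iota(x)$.*

*Proof.* Take a sequence with $\eta\to0$, normalized so that $\iota(x)=w(x)=1$. It is noncollapsed, so it has local $L^2$ curvature bounds [CN, Theorem 1.13]. It therefore subconverges to an orbifold, smoothly away from isolated points modelled on $\mathbb R^4/\Gamma$, where $\Gamma\ne1$ acts freely on $S^3$ [A, BKN].

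By Lemma 2.3 and Poincaré's inequality, $\xi$ converges to a parallel unit field on the regular part of $B_{2L}$. This excludes singular points. It also forces flatness, by the identity for Weyl tensors above. Thus the curvature tends to zero on $B_L$, and $\rho\ge L$ eventually. ∎

**Flat charts.** Given $x_i\in M$ and $s_i>0$, put $g_i=s_i^{-2}g$ and $u_i=(u-u(x_i))/(s_iw(x_i))$. A *flat chart* consists of a convex open set $\Omega\ni0$ in $\mathbb R^4$ and local diffeomorphisms $\pi_i:\Omega\to M$ with $\pi_i(0)=x_i$, such that $\pi_i^*g_i$ tends to the Euclidean metric and $u_i\circ\pi_i\to x^4$, smoothly on compact sets. By Lemma 2.3, exponential maps give a flat chart on $B_{1/2}$ whenever $s_i\le\rho(x_i)/10$ and $\eta(x_i,s_i)\to0$.

A *deck map* is a local isometry $\gamma$ with $\pi_i\circ\gamma=\pi_i$. We use the local structure theorem for collapse with bounded curvature [F, CFG]. After passing to a subsequence:

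* The deck maps converge to a closed pseudogroup $\Gamma$ of Euclidean motions.
* Short distances in $(M,g_i)$ converge to distances between $\Gamma$-orbits.
* The Killing fields whose local flows lie in $\Gamma$ form a locally constant sheaf of nilpotent Lie algebras.

Since $\Omega$ is convex, this sheaf is a single algebra $\mathfrak g$. It preserves $x^4$, so $\mathfrak g\subset\mathfrak e(3)$. If $X\in\mathfrak e(3)$ is not a translation, the generalized kernel of $\operatorname{ad}X$ consists of the screw motions about the axis of $X$. Hence either $\mathfrak g$ consists of translations, or it consists of screw motions about a unique line.

In the second case we call $P=\text{line}\times\mathbb R_{x^4}$ the *axis* of the chart. Each $X\in\mathfrak g$ then satisfies
$$|X|^2=c_X^2+\|\nabla X\|^2\operatorname{dist}(\cdot,P)^2.\tag{3.2}$$

Suppose deck maps $\gamma_i\ne\mathrm{id}$ tend to the identity. They extend to any compact convex subset of $\Omega$ by path lifting. Put $\epsilon_i=\|\gamma_i-\mathrm{id}\|_{C^1}$. The second-order equation for isometries shows that $(\gamma_i-\mathrm{id})/\epsilon_i$ subconverges in $C^1$ to a Killing field $X\ne0$. Iterates of $\gamma_i$ converge to the flow of $X$, so $X\in\mathfrak g$. We call $X$ a *normalized limit* of the $\gamma_i$.

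**Lemma 3.2.** *In a flat chart, suppose that $\operatorname{inj}_{g_i}(x_i)\to0$ and $y_i\to y\in\Omega$, where $y$ is not on an axis. Then the isotropy group $\Gamma_y$ is finite. If $j$ is its exponent, then*
$$\limsup\frac{\operatorname{inj}(x_i)}{\operatorname{inj}(\pi_iy_i)}\le j\sup_{X\in\mathfrak g\setminus0}\frac{|X(0)|}{|X(y)|}.$$
*If the chart has an axis, then $j\le2$.*

*Proof.* No nonzero element of $\mathfrak g$ vanishes at $y$, so $\Gamma_y$ is finite. If there is an axis, $\Gamma_y$ preserves $P$, $y$ and $x^4$, so it is contained in $(\mathbb Z/2)^2$.

We may assume that $\operatorname{inj}_{g_i}(\pi_iy_i)\to0$. The deck maps $\gamma_i$ of shortest loops at $\pi_iy_i$ subconverge to an element of $\Gamma_y$, so $\gamma_i^j\to\mathrm{id}$. Moreover $\gamma_i^j\ne\mathrm{id}$. Otherwise $\gamma_i$ would fix the centre of mass of an orbit, whereas nontrivial deck maps have no fixed points.

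The map $\gamma_i^j$ moves $y_i$ by at most $2j\operatorname{inj}(\pi_iy_i)$, and it moves $0$ by at least $2\operatorname{inj}(x_i)$. Now take a normalized limit. ∎

**Lemma 3.3.** *For each $\lambda>0$ there is $\epsilon>0$ with the following property. Suppose that*
$$\iota(x)\le s\le\rho(x)/10,\qquad\eta(x,s)\le\epsilon,\qquad\operatorname{vol}B_s(x)\le\epsilon\,\iota(x)^2s^2.$$
*Then $\Sigma_{u(x)}$ is a connected smooth hypersurface of intrinsic diameter at most $\lambda s$.*

*Proof.* Take a sequence with $\epsilon\to0$ and $s=1$, and pass to its flat chart. Since $\operatorname{vol}B_1\ge c\iota^4$, we have $\iota_i:=\iota(x_i)=\operatorname{inj}(x_i)\to0$.

Suppose $\dim\mathfrak g\le2$. Choose a short segment in $\{x^4=0\}$, away from any axis, whose endpoints lie in different orbits. Thicken it slightly in the $x^4$ direction to a rectangle. By Lemma 3.2 and compactness, $\operatorname{inj}\circ\pi_i\ge c\iota_i$ on this rectangle. Its image contains a curve of diameter at least $c$ on each of $c/\iota_i$ levels $u_i\in\iota_i\mathbb Z$. We obtain $c\iota_i^{-2}$ disjoint balls, each of volume at least $c\iota_i^4$. This contradicts the volume hypothesis.

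So $\mathfrak g$ consists of all translations of $\mathbb R^3$. Take a small closed disc about $0$ in $\{u_i\circ\pi_i=0\}$. For large $i$, each boundary point is carried into the interior by a deck map. The image of the disc is therefore open and closed in the level set. By Lemma 2.1(3), it is the whole level set. ∎

Consequently, if $\iota(x)\le s\le\rho(x)/10$ and $\eta(x,s)$ is below a fixed constant, then
$$c\min\{\iota(x)^2s^2,\ s\,w(x)^{-5}\}\le\operatorname{vol}B_s(x)\le Cs\,w(x)^{-5}.\tag{3.3}$$
Indeed, $w\asymp w(x)$ on $B_{s/2}(x)$, so (2.1) and volume doubling give the upper bound. If Lemma 3.3 applies with $\lambda=1/10$, then this ball carries the entire flux, and (2.1) also gives the lower bound.

## 4. The rate of collapse

Put $m=\iota w^2$, and define $\delta$ by
$$6\delta=\frac14-\frac72\cdot\frac{\alpha-1}{6-\alpha}.$$
The hypothesis $\alpha<4/3$ says exactly that $\delta>0$. Also $\delta\le1/24$.

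**Proposition 4.1.** *For all large $t$, $\max_{\Sigma_t}m\ge t^{-1/2+5\delta}$.*

*Proof.* Let $G^*(x)=\sup_{s\le r(x)/5}\operatorname{avg}_{B_s(x)}G$. On these balls $u\asymp u(x)$. Apply the maximal inequality on dyadic ranges of $u$ and use (2.2). For a large fixed $t_0$ this gives
$$\int_{\{t_0<u<t\}}u\,(G^*)^2\le C\log t.\tag{4.1}$$
Let $\kappa$ be the least eigenvalue of $A$, and fix $L\ge2$. We claim that at almost every point where $w>0$ and $u$ is large,
$$\partial_\nu\log\iota\ge\kappa-\frac CL\frac{G^*}{w^2}-C_L\frac{\iota\,(G^*)^2}{w^4},\tag{4.2}$$
with $C$ independent of $L$.

Choose $\epsilon_L>0$ small. If $\iota G^*\ge\epsilon_Lw^2$, the claim follows from $|\nabla\iota|\le1$ and $|\kappa|\le G^*/w^2$.

Otherwise, Lemma 3.1 gives $\rho\ge20L\iota$ at our point $x$. There is then a geodesic loop of length $2\iota$ at $x$; let $T$ be its unit tangent. Lemma 2.3 with $s=2L\iota$ gives, along this loop,
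$$\iota|k|\le \frac CL,\qquad \frac{\iota|\nabla^3u|}{w}\le\frac CL\frac{G^*(x)}{w^2}.$$
If $\iota$ is differentiable at $x$, first variation gives
$$2\langle\nabla\iota,\nabla u\rangle=\langle T(2\iota)-T(0),\nabla u\rangle=\int_0^{2\iota}\nabla^2u(T,T).$$
The function $\langle\nabla u,T\rangle$ vanishes somewhere on the loop, so $|\langle\nu,T(0)\rangle|\le C/L$. These three facts prove (4.2).

Multiply (4.2) by $w^5$ and integrate over $\{t_L<u<t\}$, with $t_L$ large. By Cauchy–Schwarz and (4.1), $\int G^*w^3\le C\log t$. By (3.1) and (4.1), $\int\iota w(G^*)^2=o(\log t)$. Since $L$ is arbitrary, (2.1) gives, for almost every $t$,
$$\langle\log\iota\rangle_t\ge\int_1^t\langle\kappa/w\rangle_s\,ds-o(\log t).\tag{4.3}$$

The quadratic form $|A|^2-H^2/5$ is nonnegative. Evaluate it on $A-\lambda\operatorname{diag}(-1,1,1)$, in an eigenbasis whose first vector belongs to $\kappa$. For $\lambda>0$ this gives
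$$4\kappa\ge\tfrac85H-q/\lambda-\tfrac{14}5\lambda .$$
Take $\lambda=5w/(14u)$. Then $4\langle\kappa/w\rangle_t\ge\frac85I-\frac{14}5te-1/t$. By (2.2) and (4.3),
$$4\langle\log\iota\rangle_t\ge-6Y(t)-(1+o(1))\log t.$$
Therefore
$$\langle\log m\rangle_t\ge-\tfrac72Y(t)-(\tfrac14+o(1))\log t\ge(-\tfrac12+6\delta-o(1))\log t.$$
This proves the proposition for almost every large $t$. Continuity of $m$ and properness of $u$ extend it to every large $t$. ∎

## 5. Every large level is a neck

For large $r$, the bounds $w\le C$ and $\rho w\le Cu$ give
$$cm\le\rho\le Cu^2/m.\tag{5.1}$$

**Lemma 5.1.** *Suppose $t/2\le u(x)\le2t$ and $m(x)\ge t^{-1/2+\delta}$. Then $\iota(x)/\rho(x)\to0$ uniformly as $t\to\infty$. For large $t$, we have $\eta(x,s)\le t^{-\delta/3}$ whenever $\iota(x)\le s\le\rho(x)/10$ and $sw(x)\le t^{1-\delta}$.*

*Proof.* By Cauchy–Schwarz and (2.2), for $s\le r(x)/5$,
$$\eta(x,s)^2\le\frac{C\log t}t\cdot\frac{s^2}{w(x)^4\operatorname{vol}B_s(x)}.$$
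At $s=L\iota$, with $L\geq1$, this is at most $CL^2t^{-2\delta}\log t$. Lemma 3.1 gives the first assertion.

Now increase $s$ from $\iota$. While $\eta$ stays small, (3.3) gives
$$\eta^2\le Ct^{-1}\log t\cdot\max(m^{-2},sw)\le Ct^{-\delta}\log t.$$
The second assertion follows by continuity. ∎

The next lemma says that nearby curvature can only be reached by approaching a rotation axis.

**Lemma 5.2.** *Suppose $t_i\to\infty$ and*
$$u(x_i)/t_i\to1,\qquad m(x_i)\ge t_i^{-1/2+3\delta},\qquad \rho(x_i)w(x_i)=O(t_i^{1-2\delta}).$$
*At scale $s_i=\rho(x_i)$, the exponential maps give a flat chart on $B_{1/20}$. This chart has an axis at distance at most $2$ from the origin.*

*Proof.* The chart exists by Lemma 5.1. We drop the index $i$.

Let $y_*$ attain the infimum defining $\rho(x)$. Along a minimizing geodesic from $x$ to $y_*$, the function $\rho$ decreases at unit speed, and $\rho^2|\mathrm{Rm}|=1$ at $y_*$. Follow this geodesic as long as
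$$\iota\ge t^{-\delta}\iota(x),\qquad \tfrac12\le w/w(x)\le2,$$
and call the last point $y$. Lemmas 5.1 and 2.3 apply along this arc. On the balls of radius $\rho/20$ about its points, they give
$$\rho|k|+\rho^2|\mathrm{Rm}|\le\varepsilon:=Ct^{-\delta/3}.$$
In particular $y\ne y_*$. By (5.1), $\sigma=\log\rho$ ranges over an interval of length $O(\log t)$. Hence $w/w(x)\to1$ along the arc. It follows that $\iota(y)=t^{-\delta}\iota(x)$.

Fix $\theta\in(0,1/100)$. For a geodesic loop, let $\ell$ be its length and put $a=\|\text{holonomy}-1\|$. By compactness of $O(4)$, a bounded iterate of the deck map of a shortest loop at $y$ gives a loop with
$$\ell\le C_\theta\,\iota(y)=o(\rho(y)),\qquad a\le\theta.$$
This loop is nontrivial, by the centre of mass argument in Lemma 3.2.

Continue the loop along the arc back towards $x$. While $\ell\le\rho/20$, the implicit function theorem applies and the variation field has length at most $2$. The variation formulas for length and holonomy give
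$$|d\ell/d\rho|\le a,\qquad|da/d\rho|\le C\varepsilon\ell/\rho^2.$$
As $\varepsilon\log t\to0$, we get $a\le2\theta$ and $\ell\le2\theta\rho$ throughout. So the continuation reaches $x$.

The function $\lambda=a\rho/\ell$ satisfies
$$\Big|\frac{d\log\ell}{d\sigma}\Big|\le\lambda,\qquad\frac{d\lambda}{d\sigma}\ge\lambda-\lambda^2-C\varepsilon.$$
Suppose $\lambda<1/2$ at $x$. The second inequality then gives $\lambda<1/2$ on the whole arc, and $\int\lambda\,d\sigma\le1+o(1)$. So $\ell(x)/\ell(y)$ is bounded. But $\ell(x)\ge2\iota(x)$, while $\ell(y)\le C_\theta t^{-\delta}\iota(x)$. This is a contradiction.

Thus there is a nontrivial loop at $x$ with $\ell\le2a\rho(x)$ and $a\le2\theta$. Let $\theta\to0$ slowly and take a normalized limit $X$ of the corresponding deck maps. Then $X\ne0$ and $|X(0)|\le2\|\nabla X\|$. So $X$ is not a translation, and (3.2) finishes the proof. ∎

**Proposition 5.3.** *For every large $t$ there is $x_t\in\Sigma_t$ with $m(x_t)\ge t^{-1/2+4\delta}$ and $\rho(x_t)w(x_t)\ge t^{1-2\delta}$.*

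*Proof.* Let $x_t$ maximize $m\rho^{\delta/4}$ on $\Sigma_t$. Proposition 4.1 and (5.1) give the bound on $m(x_t)$.

Suppose the second bound fails at $x_i=x_{t_i}$, where $t_i\to\infty$. Rescale so that $\rho(x_i)=1$, and let $P$ be the axis from Lemma 5.2. Choose a unit vector $\mathbf n\perp P$ pointing away from $P$ at the origin. It is tangent to $\{x^4=0\}$. Let $\pi_i$ be Fermi coordinates along the geodesic from $x_i$ in direction $\mathbf n$.

We show inductively that the $\pi_i$ form a flat chart on the $1/100$-neighbourhood of $[0,\tau]\mathbf n$, for arbitrarily large $\tau$. This holds for $\tau=0$.

Assume it for $\tau$, and put $\tau'=\tau+1/200$. Choose $y_i\to\tau'\mathbf n$ such that $x_i'=\pi_i(y_i)$ lies in $\Sigma_{t_i}$. Then $w(x_i')/w(x_i)\to1$, and $\rho(x_i')$ is bounded above and below. The point $\tau'\mathbf n$ is farther from $P$ than the origin is. So Lemma 3.2 and (3.2) give, for large $i$,
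$$m(x_i')\ge m(x_i)/3.\tag{5.2}$$
Therefore Lemma 5.2 applies at $x_i'$. The algebra $\mathfrak g$ is locally determined, so the axis found there is again $P$. Its distance from $\tau'\mathbf n$ is at least $\tau'$. Together with the Lipschitz property of $\rho$, this gives
$$\liminf\rho(x_i')\ge\max(\tau'/2,\,1-\tau')\ge1/3.\tag{5.3}$$
Thus $\mathrm{Rm}$ and $k$ tend smoothly to zero on $B_{1/61}(x_i')$, which extends the chart to $\tau'$.

For large $\tau'$, (5.2) and (5.3) contradict the maximality of $x_i$. ∎

Put $s_t=t^{1-2\delta}/(10w(x_t))$. By (3.1), $s_t\ge\iota(x_t)$. Lemma 5.1 and (3.3) give
$$\eta(x_t,s_t)\to0,\qquad\frac{\operatorname{vol}B_{s_t}(x_t)}{\iota(x_t)^2s_t^2}\le Ct^{-6\delta}\to0.\tag{5.4}$$
By Lemma 3.3, every large level is regular and connected, with intrinsic diameter $d(t)=o(s_t)$. The flow of $\nabla u/w^2$ identifies the end with $[t_1,\infty)\times N$, and
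$$g=w^{-2}dt^2+\gamma_t,\qquad\partial_t\gamma_t=2A/w.\tag{5.5}$$

**Lemma 5.4.** *$N$ is finitely covered by $T^3$.*

*Proof.* Rescale so that $s_t=1$. The curvature and diameter of $\Sigma_t$ tend to zero. By the almost flat manifold theorem, in the form of [CFG], a cover of bounded degree is a nilmanifold. Its metric is uniformly bi-Lipschitz to a left-invariant metric of uniformly bounded curvature.

Suppose the group is the Heisenberg group. Let $\ell$ be the length of the central circle, $b\ne0$ the Euler number, and $V$ the volume. The horizontal sectional curvature is $-\frac34(b\ell^2/V)^2$. Hence $\ell^2\le CV=o(\iota(x_t)^2)$, by (5.4).

So $\Sigma_t$ has a noncontractible loop at $x_t$ of length $o(\iota(x_t))$. This is impossible, because in $B_{\iota/2}(x_t)$ the level set is a nearly flat graph in normal coordinates. ∎

## 6. Proof of Theorem A

**Lemma 6.1.** *Let a metric on $T^3$ have diameter $d$ and $|\mathrm{Rm}|\le\Lambda$, with $\Lambda d^2$ sufficiently small. Then its scalar curvature satisfies $|\operatorname{avg}R|\le C\Lambda^2d^2$, with $C$ universal.*

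*Proof.* Scale to $d=1$ and use the normalized measure. Let $\omega^1,\omega^2,\omega^3$ be $L^2$-orthonormal harmonic one-forms. The functions $F^{ab}=\langle\omega^a,\omega^b\rangle-\delta^{ab}$ have mean zero and satisfy
$$\tfrac12\Delta F^{ab}=\langle\nabla\omega^a,\nabla\omega^b\rangle+\operatorname{Ric}(\omega^a,\omega^b).\tag{6.1}$$
Integration gives $\|\nabla\omega\|_2^2\le C\Lambda$. Elliptic estimates on tangent balls give $|\omega|+|\nabla\omega|\le C$. By Poincaré's inequality and volume doubling, $F$ is then uniformly small.

So the $\omega^a$ form a closed coframe, and the formula for the Christoffel symbols gives $|\nabla\omega|\le C|\nabla F|$. Multiply (6.1) by $F^{ab}$, integrate, and absorb the cubic term. This gives $\|F\|_2+\|\nabla F\|_2\le C\Lambda$. Finally, integrate the trace of (6.1), using $\sum_a\operatorname{Ric}(\omega^a,\omega^a)=R+O(\Lambda|F|)$. ∎

Write $w_t=w(x_t)$. For $10\,d(t)w_t\le\tau\le t^{1-2\delta}/100$, put
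$$\bar e=\frac1\tau\int_{t-\tau}^{t+\tau}e,\qquad\omega=\frac{d(t)w_t}\tau,\qquad s=\frac\tau{2w_t}.$$
Since $\operatorname{vol}B_s(x_t)\asymp sw_t^{-5}$, we have $\eta(x_t,s)^2\le C\tau^2\bar e\to0$. Lemma 2.3 gives, on $\Sigma_t$,
$$|k|+s\big(|\nabla k|+|k|^2+|\mathrm{Rm}|\big)\le Cw_t\bar e^{1/2}.\tag{6.2}$$
By the Gauss equation, $q=\frac45H^2-R_\Sigma+4|\nabla^\Sigma\log w|^2$. We estimate the three terms using (6.2).

* The oscillation of $H/w$ on $\Sigma_t$ is $O(\omega\bar e^{1/2})$, and its average is $I$.
* The field $\nabla^\Sigma\log w$ vanishes somewhere, so it is $O(\omega w_t\bar e^{1/2})$.
* Lemma 6.1, applied on a fixed torus cover, gives $\operatorname{avg}R_\Sigma=O(\omega^2w_t^2\bar e)$. Since $|R_\Sigma|\le Cw_t^2\bar e$ and $\operatorname{osc}\log w=O(\omega)$, we get $\langle R_\Sigma/w^2\rangle_t=O(\omega\bar e)$.

Therefore
$$-I'(t)=e(t)\le\tfrac45I(t)^2+C\omega\bar e.\tag{6.3}$$

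Let $t_{j+1}=t_j+\tau_j$ with $\tau_j=t_j^{1-2\delta}/100$. Put $I_j=I(t_j)$ and $D_j=I_j-I_{j+1}\ge0$. Integrate (6.3) over $[t_j,t_{j+1}]$ with $\tau=\tau_j/2$. Here $\omega\to0$, so for large $j$,
$$D_j\le\tfrac45\tau_jI_j^2+\tfrac1{100}(D_{j-1}+D_j+D_{j+1}).\tag{6.4}$$
Moreover $\tau_jI_j\to0$ and $\tau_{j+1}/\tau_j\to1$.

**Claim.** *$I_j\le I_{j-1}/2$ for all large $j$.*

Suppose this fails at some large $j$. Then (6.4) gives $I_{j+1}\ge0.97I_j>0$, and by induction the same holds at every later index. The numbers $z_j=D_j/(\tau_jI_j^2)$ are therefore $O(1.1^j)$. Beyond some index $j_0$ they satisfy
$$z_j\le0.8+0.02(z_{j-1}+z_j+z_{j+1}).$$
Fix a large $j$, and let $l\ge j_0$ maximize $2^{-|l-j|}z_l$. If $l>j_0$, then $z_{l\pm1}\le2z_l$, so $z_j\le z_l<1$. If $l=j_0$, then $z_j\le2^{j_0-j}z_{j_0}<1$.

Thus $1/I_{j+1}-1/I_j\le1.1\tau_j$, and so $I(t)\ge1/(2t)$ for large $t$. This contradicts (2.2), which gives $\int_1^tI\le\frac5{14}\log t+C$. The claim follows.

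Hence $I$ decays faster than any power of $t$. So $Y$ converges, and $w$ tends uniformly to a positive constant. Lemma 2.3 at scale $s_t$ gives $|\nabla^jk|\le C_jI(t/2)^{1/2}$ on $\Sigma_t$. By (5.5), $d(t)$ is bounded.

We may now take $\tau_j$ to be a large constant, and (6.4) still holds. The proof of the claim then gives $I=O(e^{-ct})$. By (5.5) and $\nabla\log w=k(\nu,\cdot)$, both $\gamma_t$ and $w$ converge exponentially with all derivatives. The limit metric is flat, by (6.2) and the Gauss equation. Rescaling $t$ proves Theorem A. ∎

## 7. Logarithmic Lipschitz vector fields

This section is finite dimensional. We use two facts about compact subanalytic subsets of $\mathbb R^D$.

**(S1) Lipschitz stratification** ([P1, Proposition 1.5], [P2]; the notion is Mostowski's). Given finitely many such sets, a large closed ball has a stratification in which each of them is a union of strata. Its skeleta $S^j$ are compact and subanalytic, and it has the following property for some $c>0$. For $x\in S^j\setminus S^{j-1}$, with $S^{j-1}\neq\emptyset$, and a unit vector $\mathbf v\in T_xS^j$, there is a $1$-Lipschitz vector field $X$ with $X(x)=c\operatorname{dist}(x,S^{j-1})\mathbf v$ whose flow preserves all strata.

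**(S2) Flat cells** [K]. A set of dimension $j$ is the union of a set of smaller dimension and finitely many disjoint $j$-dimensional *flat cells*. These are subanalytic manifolds in which every secant makes angle at most $1/10$ with every tangent plane. To obtain them, first stratify so that the tangent planes are nearly constant. Then refine into Kurdyka's cells, whose inner and outer distances agree up to a factor depending only on $D$.

Let $Q_x$ be a Lipschitz family of inner products within $1/10$ of the Euclidean one. Let $\mathcal A$ be a finite family of compact subanalytic sets. Denote by $\mathcal V(\mathcal A)$ the set of $1$-Lipschitz fields $X$ with $|X|\le1$ whose flows preserve each member of $\mathcal A$. Define
$$c_{\mathcal A}(x,y)=|x-y|^2+\sup_{X\in\mathcal V(\mathcal A)}|Q_x(X(x),y-x)|.$$
The *cost* of a finite chain $(x_l)$ is $\sum_l c_{\mathcal A}(x_l,x_{l+1})$.

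**Proposition 7.1.** *Let $F\in\mathcal A$, and let $a\ne b$ lie in $F$. The costs of chains in $F$ from $a$ to $b$ have a positive lower bound.*

*Proof.* We induct on $j=\dim F$ and then on the number of $j$-dimensional flat cells, for all $\mathcal A$ simultaneously. The case of finite $F$ is clear.

Let $\mathcal C$ be one of the cells. Apply (S1) to $\mathcal A\cup\{\{a\},\{b\}\}$, and put
$$F'=\overline{F\setminus\mathcal C}\cup S^{j-1},\qquad\mathcal A'=\mathcal A\cup\{F'\},\qquad d(x)=\operatorname{dist}(x,F').$$
The set $F'$ contains $a$ and $b$, and the induction hypothesis applies to it. For $x,y\in F$ we have
$$c_{\mathcal A}(x,y)\ge c\,d(x)|x-y|.\tag{7.1}$$
This is clear if $|x-y|\ge d(x)$. Otherwise both points lie in $\mathcal C$, and near $x$ this cell agrees with a stratum. Then (7.1) follows from (S1), applied with $\mathbf v$ nearly parallel to $y-x$, after cutting off and rescaling the field.

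Cut a chain from $a$ to $b$ into successive blocks. A block starting at $x$ ends at the first later point $x'$ with $|x'-x|\ge d(x)/2$. Such a point exists because $b\in F'$. Let $E$ be the cost of the block and $\Lambda$ its Euclidean length.

Every point of the block before $x'$ has $d\ge d(x)/2$. So (7.1) gives $d(x)\Lambda\le CE$. Also $\Lambda\ge d(x)/2$, and the last step has length at most $\sqrt E$. Hence
$$d(x)^2+d(x')^2+|x-x'|^2\le CE.$$
For $X\in\mathcal V(\mathcal A')$, the one-form $\vartheta=Q(X,\cdot)$ is uniformly Lipschitz. Summing over the block gives
$$|\vartheta_x(x'-x)|\le E+Cd(x)\Lambda\le CE.$$

Let $\hat x\in F'$ be a point nearest to $x$ for the norm $Q_x$. The flow of $X$ preserves $F'$, so $Q_x(X(\hat x),x-\hat x)=0$. Thus $|\vartheta_x(x-\hat x)|\le Cd(x)^2$, and the same holds at $x'$. These estimates give $c_{\mathcal A'}(\hat x,\hat x')\le CE$.

We have replaced the chain by one in $F'$ from $a$ to $b$, at no more than $C$ times the cost. The induction hypothesis finishes the proof. ∎

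**Corollary 7.2.** *Let $U$ be real analytic near $\bar B_{3\sigma}\subset\mathbb R^D$, and let $Q$ be as above on this ball. There are $c,C>0$ and a family $\mathcal V$ of vector fields supported in $B_{2\sigma}$, satisfying*
$$|X|+\operatorname{Lip}X\le C,\qquad|dU(X)|\le C|U|,$$
*such that every $C^1$ path $z$ in $\bar B_\sigma$ from $B_c$ to $\partial B_\sigma$ has*
$$\int\sup_{X\in\mathcal V}|Q_z(X(z),\dot z)|\,dt\ge c.$$

*Proof.* In $\mathbb R^{D+1}$, let $\mathcal A$ consist of $F=\bar B_{3\sigma}\times\{0\}$ and the graph of $U$ over this ball. Extend $Q$ to $\mathbb R^{D+1}$.

Let $z\in B_{3\sigma}$. A field in $\mathcal V(\mathcal A)$ has the form $(X,0)$ at $(z,0)$, and the form $(X_1,dU(X_1))$ at $(z,U(z))$. These two vectors differ by at most $|U(z)|$, so $|dU(X)|\le C|U|$. Let $\mathcal V$ consist of the fields $X$, multiplied by a fixed cutoff equal to $1$ on $\bar B_\sigma$.

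If the conclusion failed, there would be paths whose integrals tend to zero and whose endpoints tend to $0$ and to some $b\in\partial B_\sigma$. Fine subdivisions would give chains from $0$ to $b$ of arbitrarily small cost. This contradicts Proposition 7.1. ∎

## 8. Proof of Theorem B

Now $\alpha=1$, and $n\ge4$ since $M$ is nonflat. Scale so that $|\mathrm{Rm}_{g_0}|<1/9$. By (2.2), $e^{-Y}$ tends to some $w_\infty>0$. Put $C_0=\sup_{\{u\ge1\}}w$ and $E(t)=\int_{t-C_0}^{t+C_0}e$. Then (2.2) also gives
$$\int^\infty tE(t)\,dt<\infty.\tag{8.1}$$

**Step 1: the initial levels.** Let $(M,x_i)\to\mathbb R\times N$. The convergence is smooth, and the image of the central slice bounds a compact region $D_i$. We claim that $K\subset D_i$ for large $i$.

Otherwise a subsequence of the $D_i$ leaves every compact set. Let $b$ be a Busemann function, with sign chosen so that $\Delta b\ge0$. The measure $\Delta b$ has total mass at most $C\liminf v(2R)/R<\infty$. Every point starts a ray along which $b$ increases at unit speed. A ray starting near $x_i$ must leave the long neck through its outer end, so $\nabla b$ tends to the outward unit field there. Thus $\Delta b$ has mass at least $\operatorname{vol}N-o(1)$ within unit distance of $D_i$. This contradicts the finiteness of its mass.

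So the slice has flux $1$. The functions $u-u(x_i)$ subconverge in $C^1_{\rm loc}$. The limit has parallel gradient because $E\to0$, so it is a nonzero multiple of the $\mathbb R$-coordinate. Put $a_i=u(x_i)$. By Lemmas 2.1 and 2.3, $\Sigma_{a_i}\to(N,g_0)$ smoothly.

**Step 2: controlled levels.** Let $S$ be the space of $g_0$-divergence-free symmetric tensors. Let $\mathcal U$ be a small closed $C^{4,\beta}$ ball about $g_0$ in $g_0+S$. Call $t$ *controlled* if $\Sigma_t$ is isometric to a member of $\mathcal U$, and if $\rho\ge1$ and $w\ge w_\infty/2$ on $\Sigma_t$. The levels $a_i$ are controlled for large $i$.

Near a controlled level the equation for $u$ is uniformly elliptic. The level therefore has a uniform collar, and small balls about its points are noncollapsed. Lemma 2.3 gives
$$|\nabla^jk|\le C_jE(t)^{1/2}\quad\text{near }\Sigma_t.\tag{8.2}$$

Consider a sequence of controlled levels tending to infinity. On them $w\to w_\infty$. A fixed ray crosses them all, so any pointed limit contains a line and splits as $\mathbb R\times N'$ [CC]. By (8.2), the limit contains a smooth product $(-c,c)\times(N,\gamma)$ with $\gamma\in\mathcal U$. The splitting coordinate is affine on this product, so it is constant on $N$. Thus $N$ is open and closed in a slice $N'$, and the whole limit is $\mathbb R\times(N,\gamma)$. The convergence is therefore smooth, and $\rho>2$ on these levels eventually.

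It follows that, for large $t$, control can be lost only by reaching $\partial\mathcal U$.

**Step 3: the equation of motion.** Starting at $a_i$, use the slice theorem to parametrize the levels so that their metrics $\gamma(t)$ lie in $g_0+S$, with $\gamma(a_i)\to g_0$. This is the gauge of [YZ1, §3]; its construction does not require integrability. With $f=1/w$,
$$\dot\gamma=2fA+\mathcal L_\zeta\gamma .$$
By composing with isometries of $g_0$, we arrange that $\zeta$ lies in $\mathcal X$, the $L^2$-orthogonal complement of the Killing fields of $g_0$.

The Ricci operator is elliptic in this gauge, so $\gamma$ is bounded in every $C^j$ on controlled levels. The equation $\operatorname{div}_{g_0}\dot\gamma=0$ is an invertible elliptic equation for $\zeta\in\mathcal X$. Write $O_1$ and $O_2$ for quantities bounded by $CE^{1/2}$ and $CE$ respectively, together with any fixed number of derivatives. By (8.2) and the Gauss equation,
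$$A,\ \nabla f,\ \dot f,\ \zeta,\ \dot\gamma,\ \operatorname{Ric}_\gamma=O_1,\qquad R_\gamma=O_2.$$
In particular, the gauge persists while the levels are controlled.

Let $\bar f(t)$ be the mean of $f$ on the level. The variation formulas for hypersurfaces and the $p$-harmonic equation give
$$\dot A=-\nabla^2f+f\operatorname{Ric}_\gamma+O_2,\qquad\dot H=-\Delta f+O_2,\qquad\dot f=\frac{f^2H}{p-1}+O_2.$$
Let $\phi=O_1$ be the mean-zero solution of $-\Delta_\gamma\phi=(p-1)\bar f^{-2}(f-\bar f)$. The last two formulas give $\ddot\phi=f-\bar f+O_2$. Hence $\tilde\gamma=\gamma+2\bar f\nabla^2\phi$ satisfies
$$\ddot{\tilde\gamma}=2\bar f^2\operatorname{Ric}_\gamma+\mathcal L_{\dot\zeta}\gamma+O_2.\tag{8.3}$$

**Step 4: finite-dimensional reduction.** Let $\mathcal E(\gamma)=\int_NR_\gamma$. Let $\mathcal K\subset S$ be the kernel of the Lichnerowicz Laplacian $\Delta_L=\nabla^*\nabla-2\mathrm{Rm}$ of $g_0$, and put $W=S\cap\mathcal K^\perp$.

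The space $S$ is the sum of $\mathbb Rg_0$, the transverse traceless tensors, and the tensors $\nabla^2\psi-(\Delta\psi)g_0$. On the last two summands, the Hessian of $\mathcal E$ at $g_0$ is $-\frac12\Delta_L$ and $\frac{n-3}2\Delta_L$ respectively. It is therefore invertible on $W$. The implicit function theorem gives an analytic family $g_z\in g_0+z+W$, for small $z\in\mathcal K$, with $D\mathcal E_{g_z}|_W=0$. Put $U(z)=\mathcal E(g_z)$.

Write $\gamma=g_z+y$ with $y\in W$. Since $\operatorname{Ric}_\gamma=O_1$, we have $\|y\|_{C^{4,\beta}}\le CE^{1/2}$. The function $\mathcal E(g_z+y)-U(z)$ vanishes to second order in $y$, and so does its $z$-derivative. As $R_\gamma=O_2$, we obtain, for unit $\mathbf v\in\mathcal K$,
$$|U(z)|\le CE,\qquad D\mathcal E_\gamma(\partial_{\mathbf v}g_z)=dU(\mathbf v)+O(E).\tag{8.4}$$

Let $\theta_z(\mathbf v)$ be the $L^2(g_z)$-projection of $\partial_{\mathbf v}g_z$ orthogonal to $\{\mathcal L_{\zeta'}g_z:\zeta'\in\mathcal X\}$. It depends smoothly on $z$, because Korn's inequality holds uniformly on $\mathcal X$. Using the inner product of $L^2(g_z)$, define
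$$Q_z(\mathbf v,\mathbf v')=(\theta_z\mathbf v,\theta_z\mathbf v'),\qquad\mu(\mathbf v)=(\dot{\tilde\gamma},\theta_z\mathbf v).$$
Then $Q_0$ is the Euclidean inner product on $\mathcal K$, and $|\mu|+|\dot z|\le CE^{1/2}$.

Pair (8.3) with $\theta_z\mathbf v$. Since $\dot\zeta\in\mathcal X$ and $\gamma-g_z=O(E^{1/2})$, the Lie derivative contributes $O(E)$. Next, $R_\gamma=O_2$ and the diffeomorphism invariance of $\mathcal E$ give
$$(\operatorname{Ric}_\gamma,\theta_z\mathbf v)=-D\mathcal E_\gamma(\theta_z\mathbf v)+O(E)=-D\mathcal E_\gamma(\partial_{\mathbf v}g_z)+O(E).$$
By (8.4),
$$\dot\mu=-2\bar f^2\,dU(z)+O(E).\tag{8.5}$$
Finally, put $\hat z=z+Q_z^{-1}(\tilde\gamma-g_z,\theta_z\,\cdot\,)$. Differentiation gives
$$|\hat z-z|\le CE^{1/2},\qquad Q_{\hat z}(\dot{\hat z},\cdot)=\mu+O(E).\tag{8.6}$$

**Step 5: the cross section cannot drift.** Fix any small $\sigma>0$, and let $\mathcal V$ be the family from Corollary 7.2. For large $i$, the levels after $a_i$ stay controlled as long as $|z|\le2\sigma$. This follows from Step 2 and the bound on $y$.

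Suppose $|z|$ first reaches $2\sigma$ at a time $b_i$. For $X\in\mathcal V$, (8.4) and (8.5) give the approximate conservation law
$$\Big|\frac d{dt}\mu(X(z))\Big|\le C|dU(X)|+C|\mu||\dot z|+CE\le CE.$$
Since $X(z(b_i))=0$, we get $|\mu(X(z(t)))|\le C\int_t^\infty E$. By (8.6) and (8.1),
$$\int_{a_i}^{b_i}\sup_{X\in\mathcal V}|Q_{\hat z}(X(\hat z),\dot{\hat z})|\,dt\le C\int_{a_i}^\infty tE(t)\,dt\longrightarrow0.$$
But $\hat z(a_i)\to0$ and $\hat z$ leaves $B_\sigma$. For large $i$ this contradicts Corollary 7.2.

So for large $i$, every level beyond $a_i$ is controlled and has $|z|<2\sigma$. Since $\sigma$ is arbitrary, $\Sigma_t\to(N,g_0)$ modulo diffeomorphisms as $t\to\infty$. As $u$ is proper, Step 2 shows that every asymptotic limit is $\mathbb R\times(N,g_0)$, with smooth convergence. ∎
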